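\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Diameter estimates in almost K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the diameter and the volume of balls of almost K\"ahler metrics in a taming class in terms of the entropy of the volume form alone. The almost complex structure need not be integrable, and there is no assumption on curvature. Sobolev and Green's function estimates follow for $L^q$ densities with $q>2$. We also show that Yau's higher order estimates do not survive the loss of integrability: in every even dimension at least six, solutions of the almost K\"ahler Calabi--Yau equation can blow up while the data converge smoothly. This answers a question of Tosatti and Weinkove.
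\end{abstract}

\maketitle

\section{Introduction}

Within its cohomology class, a K\"ahler metric is determined by its volume form. Guo, Phong, Song and Sturm \cite{GPSS1} made this quantitative. They showed that an entropy bound on the volume form, together with a mild lower bound, controls the diameter, the volume of balls and the Green's function, with no hypothesis on curvature. The lower bound was removed in \cite{GPSS2,GT,V}, Sobolev inequalities were obtained in \cite{GPSS3}, and optimal exponents in \cite{ZZ}. This theory uses integrability twice. The $dd^c$-lemma supplies a potential, and Yau's theorem supplies the auxiliary Monge--Amp\`ere equations with which that potential is compared \cite{GPT}.

Neither tool exists on a general symplectic manifold. Yet controlling a metric by its volume form is the central analytic problem in Donaldson's program \cite{D} for such manifolds. The published estimates in that direction need a small Nijenhuis tensor, a curvature sign, a symmetry, or an integral bound on an unknown function \cite{W,TWY,TW,GP}. The aim of this paper is to determine which estimates remain true without integrability. We find that the diameter and volume estimates hold in every dimension, while Yau's second order estimate fails from real dimension six on.

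\medskip

We now state the general estimates. Let $(M,J)$ be a compact connected almost complex manifold of real dimension $2n\ge4$. Let $\Omega$ be a symplectic form which \emph{tames} $J$, that is, $\Omega(v,Jv)>0$ for $v\ne0$. An \emph{almost K\"ahler form} is a closed positive $(1,1)$-form $\omega$, and we identify it with the metric $\omega(\cdot,J\cdot)$. Let $\cK(M,J,\Omega)$ be the set of almost K\"ahler forms in the class $[\Omega]$. Writing $\omega^n=e^F\Omega^n$, we set
\[
\cV(M,J,\Omega,p,K)=\Big\{\omega\in\cK(M,J,\Omega):\ \int_M|F|^p\,\omega^n\le K\Big\}.
\]
We use the operator $d^cf=-df\circ J$. Unlabelled norms, and the balls $B(x,r)$, refer to the background metric $g=\Omega^{1,1}(\cdot,J\cdot)$. Our main result is the following.

\begin{theorem}\label{main}
Let $p>n$, $K>0$ and $\alpha>\frac{2np}{p-n}$. There are $C,c>0$, depending only on $M,J,\Omega,p,K,\alpha$, such that every $\omega\in\cV(M,J,\Omega,p,K)$ satisfies the following estimates.

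{\rm(a)} The diameter: $\diam(M,\omega)\le C$.

{\rm(b)} The volume of balls: for $x\in M$ and $R\in(0,1]$,
\[
\int_{B_\omega(x,R)}\omega^n\ge cR^\alpha .
\]

{\rm(c)} The potential: there are a smooth function $\varphi$ and a smooth $1$-form $b$ with
\[
\omega=\Omega+d(b-d^c\varphi),\qquad |\varphi|+|b|\le C .
\]
Moreover $\int_{B(x,r)}|\omega|\,\Omega^n\le Cr^{2n-2}|\log r|^{-p/n}$ for $x\in M$ and $r\le\frac12$.

The constants are uniform when $(J,\Omega)$ varies in a $C^\infty$-compact set of tamed pairs.
\end{theorem}

The range $p>n$ is that of \cite{GPSS1}, and the volume form needs no lower bound. Part (c) is an almost K\"ahler form of Ko\l odziej's $L^\infty$ estimate \cite{K}. Parts (a) and (b) give a compactness theorem.

\begin{corollary}\label{gh}
For $p>n$, the spaces $(M,\omega)$ with $\omega\in\cV(M,J,\Omega,p,K)$ form a precompact set in the Gromov--Hausdorff topology.
\end{corollary}

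For the Green's function we need a stronger hypothesis on the density. Put $V=\int_M\Omega^n$. We take $\omega^n$ as the volume measure, and normalize $G$ by $\Delta_\omega G(x,\cdot)=-\delta_x+V^{-1}$ and $\int_MG(x,\cdot)\,\omega^n=0$.

\begin{theorem}\label{green}
Let $q>2$, and let $\omega\in\cK(M,J,\Omega)$ satisfy $\int_Me^{qF}\Omega^n\le K$.

{\rm(a)} There are $s=s(n,q)>1$ and $C=C(M,J,\Omega,q,K)$ such that for all $f\in C^\infty(M)$,
\[
\Big(\int_M|f|^{2s}\omega^n\Big)^{1/s}\le C\int_M\big(|df|^2_\omega+f^2\big)\,\omega^n .
\]

{\rm(b)} Suppose also that $e^F\ge\gamma$, where $\gamma\ge0$ is continuous and $\{\gamma>0\}$ is connected and of full measure. Then, with $C$ depending also on $\gamma$, we have for all $x\in M$
\[
\int_M\big(|G(x,\cdot)|+|\nabla G(x,\cdot)|_\omega\big)\,\omega^n-\inf_MG(x,\cdot)\le C .
\]
The constants are uniform in $(J,\Omega)$ in the same sense as before.
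\end{theorem}

The proof of Theorem \ref{main} solves no Monge--Amp\`ere equation. It has three ingredients. The first is a $dd^c$-lemma with a bounded error $b$. The size of the kernel defining $b$ suggests a logarithmic divergence, and closedness of $\omega$ cancels it. The second is a comparison principle in which $b$ only shifts the level sets. The third is a family of explicit forms with logarithmic poles, which replace the auxiliary equations.

Several ideas come from earlier work. We regularize with the exponential map of the Chern connection, as Demailly did on complex manifolds \cite{De}. The poles are smoothings of Chirka's function (see \cite{R}). Testing against cut-offs of the distance function is in the spirit of Vu \cite{V}. The passage from Theorem \ref{main} to Theorem \ref{green} uses a real Monge--Amp\`ere equation, as in \cite{Bl,GP}.

\section{Applications to the Calabi--Yau equation}

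Given a smooth volume form $\sigma$ of total mass $V$, consider the equation
\begin{equation}\label{cy}
\omega^n=\sigma,\qquad \omega\in\cK(M,J,\Omega).
\end{equation}
Donaldson \cite{D} conjectured that when $n=2$ its solutions satisfy $C^\infty$ bounds depending only on $\Omega,J,\sigma$. The bounds are meant to be locally uniform in these data; see \cite[Conjecture 2.1]{TW}. Tosatti, Weinkove and Yau \cite{TWY} reduced such bounds, in every dimension, to an exponential integral of the solution $\psi$ of $\Delta_\omega\psi=n-\tr_\omega\Omega$. Guo and Phong \cite{GP} reduced them further to an $L^1$ bound on $\psi$. One motivation for the conjecture was the question whether a tamed $J$ on a four-manifold has a compatible symplectic form, and this has recently been settled in \cite{O}.

\subsection{Geometric estimates}
Theorems \ref{main} and \ref{green} apply directly to (\ref{cy}).

\begin{corollary}\label{cycor}
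Let $\omega_j$ solve {\rm(\ref{cy})} for data $(\Omega_j,J_j,\sigma_j)$ which converge smoothly to a tamed pair and a positive volume form. Then all the estimates of Theorems \ref{main} and \ref{green} hold uniformly in $j$. A subsequence of $(M,\omega_j)$ converges to a compact metric space, and every weak limit of the $\omega_j$ has zero Lelong numbers.
\end{corollary}

\subsection{Failure of the higher order estimates}
The possibility that Donaldson's estimates hold in all dimensions was raised in \cite[Remark 1.1]{TWY}, and posed as Question 2.2 in \cite{TW}. The answer is negative, even when $J$ is fixed and $\Omega$ is compatible with it.

\begin{theorem}\label{blow}
For every $n\ge3$ there are a compact almost K\"ahler manifold $(M^{2n},J,\Omega)$, a smooth positive volume form $\sigma$, and forms $\omega_\varepsilon\in\cK(M,J,\Omega)$ such that, as $\varepsilon\to0$,
\[
\omega_\varepsilon^n\to\sigma\ \text{ in }C^\infty(M),\qquad \sup_M|\omega_\varepsilon|\to\infty .
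\]
\end{theorem}

In this example $\omega_\varepsilon$ tends to zero along a foliation of a submanifold by hyperbolic $J$-holomorphic curves. No closed curve is contracted, so the cohomology class does not obstruct the degeneration. By \cite{TWY}, the oscillation of $\psi$ is unbounded along the family, whereas the potential $\varphi$ of Theorem \ref{main} stays bounded.

\subsection{The role of the hypotheses}
For K\"ahler metrics, the function $\gamma$ can be discarded and the class need only stay bounded \cite{GPSS2,GT,V}. This is no longer so in our setting.

\begin{theorem}\label{sharp}
There is a compact almost K\"ahler four-manifold $(M,J,\Omega)$ with the following properties.

{\rm(a)} There are a continuous $\gamma\ge0$, vanishing exactly on a smooth hypersurface, and forms $\omega_\varepsilon\in\cK(M,J,\Omega)$ with $\gamma\le e^{F_\varepsilon}\le C$, such that $\sup_x\int_M|G_\varepsilon(x,\cdot)|\,\omega_\varepsilon^2\to\infty$.

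{\rm(b)} There are almost K\"ahler forms $\omega_j$ for $J$ with $[\omega_j]\cdot[\Omega]\le C$, $[\omega_j]^2\ge c$ and $\omega_j^2\le C\Omega^2$, such that $\diam(M,\omega_j)\to\infty$.
\end{theorem}

The hypothesis $\dim_{\mathcal H}\{\gamma=0\}<2n-1$ of \cite{GPSS1} implies the one in Theorem \ref{green}(b). Part (a) shows that this dimension threshold is sharp for almost K\"ahler four-manifolds.

Two questions are left open. We do not decide Donaldson's conjecture in dimension four, and we do not know whether an entropy bound suffices in Theorem \ref{green}.

\section{Potentials of almost K\"ahler forms}\label{secpot}

\noindent\emph{Notation.} We write $\chi=\Omega^{1,1}$, $|E|=\int_E\Omega^n$ and $\mu(E)=\int_E\omega^n$. For a covector $\zeta$, put $\zeta^c=-\zeta\circ J$. If a $2$-form $\Xi$ tames $J$, then $|\cdot|_\Xi$ is the norm of the Hermitian metric $\Xi^{1,1}(\cdot,J\cdot)$. The letters $C,c$ denote positive constants independent of $\omega$. They depend on $(J,\Omega)$ only through finitely many derivatives and a lower bound for $\chi$, which gives the uniformity claimed above.

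In this section $\omega\in\cK(M,J,\Omega)$ is arbitrary.

\begin{lemma}\label{alg}
If $\Xi$ tames $J$, then $\Xi^n\ge(\Xi^{1,1})^n$, and for all covectors $\zeta,b$,
\[
n\,\zeta\wedge(\zeta^c-b)\wedge\Xi^{n-1}\ge-\tfrac14|b|^2_\Xi\,\Xi^n .
\]
Moreover $\int_M|\omega|\,\Omega^n\le C$.
\end{lemma}

\begin{proof}
The matrix of $\Xi(\cdot,J\cdot)$ is the sum of the positive matrix of $\Xi^{1,1}(\cdot,J\cdot)$ and a skew matrix. Adding a skew matrix to a positive one does not decrease the determinant, which gives the first claim.

Define $X$ by $i_X\Xi=-\zeta$. Contracting $\beta\wedge\Xi^n=0$ with $X$ gives $n\,\zeta\wedge\beta\wedge\Xi^{n-1}=\beta(X)\Xi^n$ for every covector $\beta$. Since $\zeta^c(X)=\Xi(X,JX)=|X|^2_\Xi$, the left side of the second claim equals $(|X|_\Xi^2-b(X))\Xi^n$, and the claim follows.

Finally, write $\omega=\sum\zeta_j\wedge\zeta_j^c$ at a point. The same identity with $\Xi=\Omega$ gives $|\omega|\,\Omega^n\le C\omega\wedge\Omega^{n-1}$, and the right side has integral $CV$.
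\end{proof}

Let $\nabla$ be the Chern connection of $(g,J)$. It preserves $g$ and $J$, and its torsion $T$ has no $(1,1)$-part. Thus $T=T'+N$, where $T'$ is complex linear and $N$ is antilinear in each argument. In particular $T(\xi,J\xi)=0$. Let $E(x,\xi)=\exp_x\xi$ be the exponential map of $\nabla$, and let $P$ be parallel transport along $t\mapsto\exp_x t\xi$, $0\le t\le1$. We fix a small $r_0<\frac12$. For $r\le r_0$ the set $D(x,r)=\exp_x\{|\xi|<r\}$ lies between $B(x,r/2)$ and $B(x,r)$.

For $v\in T_xM$, let $v^H$ and $v^V$ be its horizontal and vertical lifts at $\xi$. Then
\begin{equation}\label{jac}
\begin{split}
P^{-1}dE(v^H)&=v+T(\xi,v)+O(|\xi|^2|v|),\\
P^{-1}dE(v^V)&=v+\tfrac12T(\xi,v)+O(|\xi|^2|v|).
\end{split}
\end{equation}
Indeed, in a parallel frame the Jacobi equation reads $Y'=Z+T(\xi,Y)$, $Z'=O(|\xi|^2|Y|)$, and the two initial values of $(Y,Z)$ are $(v,0)$ and $(0,v)$.

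Put $W=E^*\omega$, a closed form on $\{|\xi|<2r_0\}\subset TM$. Put also $\hat\omega=P^*\omega_{E(x,\xi)}$, a positive $(1,1)$-form on $T_xM$ depending on $\xi$. By (\ref{jac}), the restriction of $W$ to a fibre is $\hat\omega+O(|\xi||\hat\omega|)$.

Away from the zero section, define
\[
\vartheta=|\xi|^{-2}g(J\xi,\nabla\xi),\qquad \Pi=d\vartheta,\qquad \Lambda=c_n\Pi^{n-1},
\]
where $c_n>0$ makes the integral of $\vartheta\wedge\Lambda$ over the spheres of a fibre equal to $1$. The forms $\vartheta$ and $d|\xi|$ vanish on horizontal vectors. The form $\Pi$ has no mixed component. Its horizontal component is a bounded curvature term, and its vertical component is $dd^c\log|\xi|$, whose kernel is the complex line through $\xi$. So on a fibre $\Pi^n=0$, and for every $2$-form $\beta$,
\begin{equation}\label{rad}
\Lambda\wedge\beta=c'_n|\xi|^{-2n}\beta(\xi,J\xi)\,d\xi,\qquad c_n'>0 .
\end{equation}
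We define
\[
m_x(t)=\int_{\{\xi\in T_xM:\,|\xi|<t\}}\Lambda\wedge W,\qquad \nu(t)=\sup_{x\in M}m_x(t).
\]
The next lemma is Lelong's monotonicity formula in this setting.

\begin{lemma}\label{mono}
If $r_0$ is small enough, then for $t\le r\le r_0$ the number $m_x(t)$ is comparable to $t^{2-2n}\int_{D(x,t)}|\omega|\,\Omega^n$, and $m_x(t)\le2m_x(r)$. Furthermore
\begin{equation}\label{two}
\begin{split}
\int_{|\xi|<r}|\xi|^{3-2n}|\hat\omega|\,d\xi&\le Cr\,m_x(r),\\
\int_{|\xi|<r}|\xi|^{-2n}|W(\xi,J\xi)|\,d\xi&\le Cm_x(r).
\end{split}
\end{equation}
In particular $\nu\le C$ on $(0,r_0]$.
\end{lemma}

\begin{proof}
Let $\omega_{\rm euc}$ be the standard form of $T_xM$. Two applications of Stokes' theorem give
\[
m_x(t)=c_nt^{2-2n}\int_{|\xi|<t}W\wedge(2\omega_{\rm euc})^{n-1},
\]
which proves the comparability. Let $m^*=\sup_{t\le r}m_x(t)$, a finite number. Summing over dyadic annuli bounds the first integral in (\ref{two}) by $Crm^*$. Since $W(\xi,J\xi)\ge-C|\xi|^3|\hat\omega|$, formula (\ref{rad}) gives $m_x(t)\le m_x(r)+Crm^*$. Hence $m^*\le2m_x(r)$ when $r_0$ is small. The negative part of the integrand in (\ref{rad}) contributes at most $Crm^*$, so the second bound in (\ref{two}) follows too. Lemma \ref{alg} bounds $\nu(r_0)$.
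\end{proof}

Fix a smooth nonincreasing function $h$ with $h=1$ on $[0,\frac12]$ and $h=0$ near $[1,\infty)$. Write $h_r=h(|\xi|/r)$. The cancellation mentioned in the introduction is the following.

\begin{lemma}\label{cancel}
If $B$ is an antilinear endomorphism of $T_xM$, then
\[
\Big|\int_{T_xM}h_r|\xi|^{-2n}W(B\xi,\xi)\,d\xi\Big|\le C|B|\,m_x(r).
\]
\end{lemma}

\begin{proof}
Consider the linear vector fields $X=-\frac12JB\xi$, $Y=\xi$ and $Z=J\xi$ on $T_xM$. Then $[X,Y]=[Y,Z]=0$, and antilinearity gives $[X,Z]=B\xi$. The identity $dW(X,Y,Z)=0$ therefore reads
\[
W(B\xi,\xi)=-X\big(W(Y,Z)\big)+Y\big(W(X,Z)\big)-Z\big(W(X,Y)\big).
\]
Multiply by $k=h_r|\xi|^{-2n}$ and integrate by parts. The boundary terms on $|\xi|=\epsilon$ are $O(\epsilon^2)$, and $\dv(kZ)=0$. The integral in the lemma thus equals
\[
\int\dv(kX)\,W(\xi,J\xi)\,d\xi-\int\dv(kY)\,W(X,Z)\,d\xi .
\]
We have $|\dv(kX)|\le C|B||\xi|^{-2n}$ on $|\xi|<r$, so (\ref{two}) controls the first term. The function $\dv(kY)=|\xi|^{-2n}Y(h_r)$ is supported in $r/2\le|\xi|\le r$. Hence the second term is at most $C|B|r^{2-2n}\int_{|\xi|<r}|\hat\omega|\,d\xi\le C|B|m_x(r)$.
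\end{proof}

We define the potential at scale $r$ by
\begin{equation}\label{phir}
\varphi_r(x)=\int_0^rh(t/r)\,m_x(t)\,\frac{dt}t\ \ge0 .
\end{equation}

\begin{proposition}\label{ddc}
For $r\le r_0$ the function $\varphi_r$ is smooth. There are a smooth closed $2$-form $\Theta_r$ and a smooth $1$-form $b_r$ such that
\[
\omega=\Theta_r+d(b_r-d^c\varphi_r),
\]
\[
|b_r|\le C\nu(r),\qquad|\Theta_r|\le Cr^{-2}\nu(r),\qquad\Theta_r^{1,1}\ge-C\nu(r)\chi .
\]
\end{proposition}

\begin{proof}
\noindent{\bf(1).} Let $\pi_*$ be integration along the fibres of $TM$, and put $H=\int_{|\xi|}^\infty h(t/r)\,dt/t$. By Fubini's theorem, $\varphi_r=\pi_*(H\,\Lambda\wedge W)$. Set
\[
a_r=\pi_*(h_r\,\vartheta\wedge\Lambda\wedge W),\qquad
\Theta_r=-\pi_*\big((dh_r\wedge\vartheta+h_r\Pi)\wedge\Lambda\wedge W\big).
\]
The singularities at $\xi=0$ are integrable. They remain so after differentiation in $x$ in a local unitary frame, so all three objects are smooth.

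Apply Stokes' theorem on $\{|\xi|\ge\epsilon\}$ and let $\epsilon\to0$. For $H\Lambda\wedge W$ the boundary term tends to zero. For $h_r\vartheta\wedge\Lambda\wedge W$ it tends to the restriction of $W$ to the zero section, by our choice of $c_n$. Hence
\[
d\varphi_r=-\pi_*(h_r\,d\log|\xi|\wedge\Lambda\wedge W),\qquad da_r=\omega-\Theta_r .
\]
So $\Theta_r$ is closed, and the decomposition holds with $b_r=a_r+d^c\varphi_r$.

\medskip\noindent{\bf(2).} We estimate $\Theta_r$. On a fibre, $\varrho=-dh_r\wedge\vartheta\wedge\Lambda$ is a probability measure on $r/2\le|\xi|\le r$ with density at most $Cr^{-2n}$. For unit vectors $v,w$ we claim that
\[
\Theta_r(v,w)=\int W(v^H,w^H)\,\varrho+O(m_x(r)).
\]
Indeed, $\Pi$ has no mixed component and $\Pi^n$ vanishes on fibres. Every other term therefore contains one horizontal factor of $\Pi$ and the vertical part of $W$. The term of this kind containing $dh_r$ is at most $Cr^{2-2n}\int_{|\xi|<r}|\hat\omega|\,d\xi$. The one containing $h_r\Pi^n$ is controlled by (\ref{rad}) and (\ref{two}). The claim gives the bound for $|\Theta_r|$.

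By (\ref{jac}), $W(v^H,(Jv)^H)=\hat\omega(u,Ju+e)$ for some vectors $u,e$ with $|e|\le C|\xi|$. The Cauchy--Schwarz inequality for $\hat\omega$ gives
\[
\hat\omega(u,Ju+e)\ge-\tfrac14\hat\omega(e,Je)\ge-C|\xi|^2|\hat\omega| .
\]
Integrating against $\varrho$ proves the lower bound for $\Theta_r^{1,1}$.

\medskip\noindent{\bf(3).} We estimate $b_r$. By (\ref{rad}),
\begin{align*}
a_r(v)&=c_n'\int h_r|\xi|^{-2n}\,W(v^H,\xi^V)\,d\xi,\\
d\varphi_r(v)&=c_n'\int h_r|\xi|^{-2n}\,W(v^H,(J\xi)^V)\,d\xi .
\end{align*}
We have $b_r(v)=a_r(v)-d\varphi_r(Jv)$. Let $|v|=1$. Using (\ref{jac}), $T(\xi,J\xi)=0$ and the $J$-invariance of $\hat\omega$, we find, modulo $O(|\xi|^3|\hat\omega|)$,
\begin{align*}
W(v^H,\xi^V)&\equiv\hat\omega\big(v+T'(\xi,v)+N(\xi,v),\ \xi\big),\\
W((Jv)^H,(J\xi)^V)&\equiv\hat\omega\big(v-JT(\xi,Jv),\ \xi\big)\\
&=\hat\omega\big(v+T'(\xi,v)-N(\xi,v),\ \xi\big).
\end{align*}
The difference is $2\hat\omega(N(\xi,v),\xi)\equiv2W(N(\xi,v),\xi)$. The errors are controlled by (\ref{two}). The map $\xi\mapsto N(\xi,v)$ is antilinear, so Lemma \ref{cancel} gives $|b_r|\le Cm_x(r)$.
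\end{proof}

\begin{corollary}\label{global}
Let $\varphi=\varphi_{r_0}$. There is a smooth $1$-form $b$ with
\[
\omega=\Omega+d(b-d^c\varphi),\qquad|b|\le C .
\]
For $r\le r_0$ and $t>0$ we have $0\le\varphi_r\le\varphi$, and
\begin{equation}\label{int}
\int_M\varphi_r\,\Omega^n\le Cr^2,\qquad|\{\varphi>t\}|\le Ce^{-ct}.
\end{equation}
\end{corollary}

\begin{proof}
The form $\Theta_{r_0}-\Omega$ is exact and bounded. By the $L^k$ estimates for the Hodge Laplacian with $k>2n$, it has a bounded smooth primitive $b'$. Take $b=b_{r_0}+b'$. The inequality $\varphi_r\le\varphi$ is clear from (\ref{phir}).

Fubini's theorem and Lemma \ref{alg} give $\int_Mm_x(t)\,\Omega^n(x)\le Ct^2$, which yields the first bound in (\ref{int}). Since $m_x(t)\le C$, the $L^k$ norm of $x\mapsto m_x(t)$ is at most $Ct^{2/k}$ for all $k\ge1$. By Minkowski's inequality $\|\varphi\|_{L^k}\le Ck$, and the second bound follows.
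\end{proof}

\section{$L^\infty$-estimates}

We begin with the comparison principle. For $b=0$ it has the familiar form from pluripotential theory.

\begin{lemma}\label{comp}
Let $\omega\in\cK(M,J,\Omega)$, and let $\Xi$ be a closed $2$-form taming $J$. Suppose that $\omega=\Xi+d(b-d^cu)$, where $u$ and $b$ are smooth and $|b|^2_\Xi\le4\Gamma$. Then for all $L\in\R$ and $\eta\in(0,1)$,
\[
\int_{\{u>L\}}\Xi^n\le\mu\big(\{u>L-\Gamma\log(1/\eta)\}\big)+nV\eta .
\]
\end{lemma}

\begin{proof}
For $0\le t<1$ put $\Xi_t=(1-t)\Xi+t\omega$ and $u_t=u-\Gamma\log(1-t)$. The form $\Xi_t$ tames $J$, and $|b|^2_{\Xi_t}\le4\Gamma/(1-t)$. Let $\Phi$ be smooth and nondecreasing. Stokes' theorem gives
\begin{align*}
\frac d{dt}\int_M\Phi(u_t)\,\Xi_t^n
=\int_M\Phi'(u_t)\Big(\frac\Gamma{1-t}\,\Xi_t^n+n\,du\wedge(d^cu-b)\wedge\Xi_t^{n-1}\Big),
\end{align*}
and this is nonnegative by Lemma \ref{alg}. Take $t=1-\eta$, and let $\Phi$ increase to the characteristic function of $(L,\infty)$. We obtain $\int_{\{u>L\}}\Xi^n\le\int_S\Xi_t^n$, where $S=\{u_t>L\}$. By Lemma \ref{alg} again, $\Xi_t^n\ge t^n\omega^n$. Since $\int_M\Xi_t^n=V$,
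\[
\int_S\Xi_t^n\le V-t^n\big(V-\mu(S)\big)\le\mu(S)+nV\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{pole}
For $x\in M$ and all small $\rho>0$ there is $v=v_{x,\rho}\in C^\infty(M)$ with
\[
-C\log(1/\rho)\le v\le0,\qquad(dd^cv)^{1,1}\ge-C\chi\ \text{ on }M,
\]
and with $(dd^cv)^{1,1}\ge c\rho^{-2}\chi$ on $D(x,\rho)$.
\end{lemma}

\begin{proof}
Use the coordinates $z=\exp_x^{-1}$, in which $J$ is standard up to $O(|z|)$. For any function $f$,
\begin{equation}\label{levi}
dd^cf(e,Je)=D^2f(e,e)+D^2f(Je,Je)+O(|Df||e|^2).
\end{equation}
Let $w=(|z|^2+\rho^2)^{1/2}$, and let $e$ be a Euclidean unit vector. Then
\[
dd^c(w^2)(e,Je)=4+O(w),\qquad(dw\wedge d^cw)(e,Je)\le|z|^2w^{-2}+O(w).
\]
By the chain rule,
\[
dd^c\log w\,(e,Je)\ge\frac{2\rho^2}{w^4}-\frac Cw,\qquad dd^cw\,(e,Je)\ge\frac{1-Cw}w .
\]
So for a fixed large $A$, we have $dd^c(\log w+Aw)(e,Je)\ge2\rho^2w^{-4}$ on a fixed small ball. Multiply $\log w+Aw$ by a fixed cut-off function supported in that ball, and subtract a constant.
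\end{proof}

From now on $\omega\in\cV(M,J,\Omega,p,K)$ with $p>n$. Splitting a set $S$ according to whether $e^F\le|S|^{-1/2}$ shows that
\begin{equation}\label{ent}
\mu(S)\le C\big|\log|S|\big|^{-p}\qquad\text{if }|S|\le\tfrac12 .
\end{equation}

\begin{proposition}\label{decay}
For $r\le r_0$ we have $\nu(r)\le C|\log r|^{-p/n}$.
\end{proposition}

\begin{proof}
Let $C_0$ be a common value for the constants $C$ in Lemma \ref{mono}, Proposition \ref{ddc}, Corollary \ref{global} and Lemma \ref{pole}. Write $r=e^{-\ell}$ and $\rho=r^2$. We show that there are $\ell_0$ and $C_1\ge1$ with the following property:
\begin{equation}\label{step}
\ell\ge\ell_0,\quad C_1\ell^{-p/n}\le s\le C_0,\quad\nu(r)\le s\quad\Longrightarrow\quad\nu(r^2)\le2^{-p/n}s .
\end{equation}
Assume that $\ell$ is large, $\ell^{-p/n}\le s\le C_0$ and $\nu(r)\le s$, but that $m_x(\rho)>2^{-p/n}s$ for some $x$. The constants below do not depend on $s$ or $\ell$.

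\medskip\noindent{\bf(1).} If $y\in D(x,\rho)$, then $D(x,\rho)\subset D(y,4\rho)$. Lemma \ref{mono} gives $m_y(t)\ge cs$ for $4\rho\le t\le r$. By (\ref{phir}),
\begin{equation}\label{deep}
\varphi_r\ge c_1s\ell\qquad\text{on }D(x,\rho).
\end{equation}

\noindent{\bf(2).} Put $\lambda=4C_0s/(1+4C_0s)$. This number is comparable to $s$, and $(1-\lambda)C_0s=\lambda/4$. Choose $\varepsilon=c_2s$ with $c_2$ so small that $C_0\varepsilon\le\lambda/4$ and $2C_0c_2\le c_1/4$. With $v=v_{x,\rho}$, define
\[
\Xi=(1-\lambda)\Theta_r+\lambda\Omega+\varepsilon\,dd^cv,\qquad u=(1-\lambda)\varphi_r+\lambda\varphi+\varepsilon v .
\]
Then $\Xi^{1,1}\ge\frac\lambda2\chi$ on $M$, and $\Xi^{1,1}\ge c\varepsilon\rho^{-2}\chi$ on $D(x,\rho)$. Hence $\int_{D(x,\rho)}\Xi^n\ge cs^n$. Moreover
\[
\omega=\Xi+d(b'-d^cu),\qquad b'=(1-\lambda)b_r+\lambda b,\qquad|b'|^2_\Xi\le Cs .
\]
By (\ref{deep}) and $\varphi\ge\varphi_r$, we have $u>c_1s\ell/2$ on $D(x,\rho)$. Apply Lemma \ref{comp} with $L=c_1s\ell/2$ and $\eta=e^{-c_3\ell}$. We choose $c_3$ so small that the level drops by at most $c_1s\ell/4$. This gives
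\[
cs^n\le\mu(S)+nVe^{-c_3\ell},\qquad S=\{u>c_1s\ell/4\}.
\]

\noindent{\bf(3).} Since $v\le0$ and $\lambda\le Cs$, we have $S\subset\{\varphi_r>c_1s\ell/8\}\cup\{\varphi>c\ell\}$. By (\ref{int}) and $s\ge\ell^{-p/n}$,
\[
|S|\le\frac{Ce^{-2\ell}}{s\ell}+Ce^{-c\ell}\le e^{-c'\ell}.
\]
Now (\ref{ent}) gives $s^n\le C\ell^{-p}$. Taking $C_1^n>C$ proves (\ref{step}).

\medskip
Finally choose $\ell_1\ge\ell_0$ with $C_1\ell_1^{-p/n}\le C_0$. Induction on $k$ using (\ref{step}) gives $\nu(e^{-2^k\ell_1})\le C_02^{-kp/n}$. The monotonicity in Lemma \ref{mono} covers the remaining radii.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}(c).}
The mass bound is Proposition \ref{decay}. Since $p>n$, formula (\ref{phir}) gives $0\le\varphi\le C\int_0^{r_0}|\log t|^{-p/n}\,dt/t\le C$. The rest is Corollary \ref{global}. \qed

\section{Diameter and volume estimates}

Fix $x_0\in M$ and write $B_R=B_\omega(x_0,R)$. Fix $\delta>0$ so small that $n'=n(1+6\delta)<p$. The next lemma says that if a ball has small volume, then the ball of half the radius has much smaller volume.

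\begin{lemma}\label{half}
For each $\kappa>0$ there is $\ell_0\ge1$ such that, for $R\in(0,1]$ and $\ell\ge\ell_0R^{-\kappa}$,
\[
\mu(B_R)\le R^{2n}\ell^{-n'}\quad\Longrightarrow\quad\mu(B_{R/2})\le C\ell^{-p}.
\]
\end{lemma}

\begin{proof}
Choose a smooth $f:M\to[0,1]$ supported in $B_R$, with $f=1$ on $B_{R/2}$ and $|df|_\omega\le4/R$. Put
\[
\rho=e^{-\ell},\quad\eta=e^{-\ell^\delta},\quad k=R^2\ell^{-2\delta},\quad\lambda=R^2\ell^{-4\delta},\quad\varepsilon=R^2\ell^{-1-5\delta}.
\]
Several inequalities below hold once $\ell_0$ is large. Note that $R\ge\ell^{-1/\kappa}$.

For any $x\in M$, let $v=v_{x,\rho}$ and define
\[
\Xi=(1-\lambda)\omega+\lambda\Omega+\varepsilon\,dd^cv,\qquad u=kf+\lambda\varphi+\varepsilon v,\qquad b'=\lambda b+k\,d^cf .
\]
Then $\omega=\Xi+d(b'-d^cu)$ and $\Xi^{1,1}\ge\frac12(\omega+\lambda\chi)$. Consequently
\[
|b'|^2_\Xi\le C(\lambda+k^2R^{-2})\le CR^2\ell^{-4\delta}.
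\]
So in Lemma \ref{comp} the level drops by at most $CR^2\ell^{-3\delta}\le k/8$. By Theorem \ref{main}(c) we also have $|u-kf|\le C(\lambda+\varepsilon\ell)\le k/8$. Thus $\{f>\frac12\}\subset\{u>3k/8\}$ and $\{u>k/4\}\subset B_R$. Lemma \ref{comp} with $L=3k/8$ gives
\[
\int_{\{f>1/2\}}\Xi^n\le\mu(B_R)+nV\eta\le\varepsilon^n\ell^{-n\delta}+nV\eta .
\]
On $D(x,\rho)$ we have $\Xi^n\ge c\varepsilon^n\rho^{-2n}\Omega^n$. The ratio $\eta/\varepsilon^n$ is small for large $\ell_0$. Hence $\{f>\frac12\}$ fills at most half of $D(x,\rho)$, for every $x\in M$.

The Euclidean Poincar\'e inequality now applies to $(f-\frac12)_+$ on each $D(x,\rho)$. Sum it over a covering with bounded overlap. Since $|df|^2\le C|\omega||df|^2_\omega$, Lemma \ref{alg} gives
\[
|B_{R/2}|\le4\int_M(f-\tfrac12)_+^2\,\Omega^n\le C\rho^2\int_M|df|^2\,\Omega^n\le C\rho^2R^{-2}\le\rho .
\]
The lemma follows from (\ref{ent}).
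\end{proof}

\noindent\emph{Proof of Theorem \ref{main}(a), (b).}
Choose $\delta$ so small that $\alpha\ge2np/(p-n')$, and put $\kappa=(\alpha-2n)/n'$. Then $\kappa p\ge\alpha$. Suppose that $\mu(B_R)\le cR^\alpha$ for some $R\le1$, where $c$ is small. Lemma \ref{half} with $\ell=c^{-1/n'}R^{-\kappa}$ gives
\[
\mu(B_{R/2})\le Cc^{p/n'}R^{\kappa p}\le c(R/2)^\alpha,
\]
because $p>n'$. By iteration, $\mu(B_{2^{-j}R})\le c(2^{-j}R)^\alpha$ for all $j$. This is impossible for a smooth metric, since $\alpha>2n$. We have proved (b).

A minimizing geodesic of length $D$ carries at least $D/2$ points at mutual distance at least $2$. The unit balls around them are disjoint, so $D\le2V/c$. This proves (a). \qed

\medskip
\noindent\emph{Proof of Corollary \ref{gh}.}
By (b), an $R$-separated set has at most $Vc^{-1}(R/2)^{-\alpha}$ points. Together with (a), this is Gromov's criterion for precompactness. \qed

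\section{The Sobolev inequality and the Green's function}

In this section $\int_Me^{qF}\Omega^n\le K$ with $q>2$. The entropy is then bounded for every $p$, so Theorem \ref{main}(c) applies. For a $2$-form $\beta$ write $\tr_\omega\beta=n\,\beta\wedge\omega^{n-1}/\omega^n$, and put $\tau=\tr_\omega\Omega=\tr_\omega\chi$. Since $\omega$ is closed, $\Delta_\omega f=\tr_\omega dd^cf$ is the Riemannian Laplacian. Every covector satisfies $|\zeta|^2_\omega\le\tau|\zeta|^2$.

\begin{lemma}\label{hardy}
For all $f\in C^\infty(M)$,
\[
\int_M\tau f^2\,\omega^n\le C\int_M\big(|df|^2_\omega+f^2\big)\,\omega^n .
\]
\end{lemma}

\begin{proof}
Let $A\ge1$ be a uniform bound for $|b|$, and put $k=1/(2A^2)$. Taking the trace in Theorem \ref{main}(c) gives $\tau=n+\Delta_\omega\varphi-\tr_\omega db$. Multiply by $f^2e^{k\varphi}$ and integrate by parts, using $|b|_\omega\le A\sqrt\tau$. With all norms taken with respect to $\omega$, we obtain
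\begin{align*}
\int_M(\tau-n)f^2e^{k\varphi}\omega^n
&\le\int_Me^{k\varphi}\Big(-kf^2|d\varphi|^2+kAf^2|d\varphi|\sqrt\tau\\
&\qquad\qquad\qquad+2|f||df|\big(|d\varphi|+A\sqrt\tau\big)\Big)\omega^n\\
&\le\int_Me^{k\varphi}\Big(\tfrac12\tau f^2+C|df|^2\Big)\omega^n .
\end{align*}
The lemma follows because $\varphi$ is bounded.
\end{proof}

The next estimate is a case of Serre's compensated integrability \cite{S}. We include its proof.

\begin{lemma}\label{abp}
Let $n_*=2n/(2n-1)$. For all $f\in C^\infty(M)$,
\[
\big\|f^2e^{(1-1/n)F}\big\|_{L^{n_*}(\Omega^n)}\le C\int_M\big(|df|^2_\omega+\tau f^2\big)\,\omega^n .
\]
\end{lemma}

\begin{proof}
A fixed cut-off function $\zeta$ satisfies $|d\zeta|^2_\omega\le C\tau$. We may therefore assume that $f$ is supported in the half ball of a coordinate unit ball $U$. Let $k>0$ be smooth on $\overline U$, with $\|k\|_{L^{2n}}=1$. By \cite{CNS} there is a smooth convex $v$ with $\det D^2v=k^{2n}$ in $U$ and $v=0$ on $\partial U$. Alexandrov's estimate gives $|v|\le C$, and convexity then gives $|Dv|\le C$ on the half ball.

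The inverse metric of $\omega$ has determinant comparable to $e^{-2F}$. Sum (\ref{levi}) over an $\omega$-unitary frame and use the arithmetic-geometric mean inequality. On the half ball this gives $\Delta_\omega v\ge c\,e^{-F/n}k-C\tau$. Hence
\begin{align*}
c\int_Mf^2k\,e^{(1-1/n)F}\Omega^n&\le\int_M\big(2|f||df|_\omega|dv|_\omega+C\tau f^2\big)\,\omega^n\\
&\le C\int_M\big(|df|^2_\omega+\tau f^2\big)\,\omega^n .
\end{align*}
Taking the supremum over $k$ proves the lemma.
\end{proof}

\noindent\emph{Proof of Theorem \ref{green}.}
{\bf(1).} For $1<s<n_*$, H\"older's inequality gives
\[
\int_M|f|^{2s}\omega^n\le\big\|f^2e^{(1-1/n)F}\big\|^s_{L^{n_*}}\Big(\int_Me^{q_sF}\Omega^n\Big)^{1-s/n_*},
\]
where $q_s=n_*(1-s+s/n)/(n_*-s)$. As $s\to1$ we have $q_s\to2$, so we can fix $s>1$ with $0<q_s\le q$. Lemmas \ref{hardy} and \ref{abp} now give (a).

\medskip\noindent{\bf(2).} Assume $e^F\ge\gamma$. We claim that the first eigenvalue of $-\Delta_\omega$ has a uniform positive lower bound. The argument is by contradiction, as in \cite{GPSS1}. Suppose there are $\omega_j$ and $f_j$ with
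\[
\int_Mf_j\,\omega_j^n=0,\qquad\int_Mf_j^2\,\omega_j^n=1,\qquad\int_M|df_j|^2_{\omega_j}\omega_j^n\to0 .
\]
On a connected smooth domain $U\Subset\{\gamma>0\}$, the $f_j$ are bounded in $L^2(U,\Omega^n)$, and
\[
\Big(\int_U|df_j|\,\Omega^n\Big)^2\le C\int_M|df_j|^2_{\omega_j}\omega_j^n\cdot\int_U|\omega_j|\,\gamma^{-1}\,\Omega^n\to0 .
\]
Such domains exhaust a connected set of full measure. So a subsequence of $f_j$ converges in $\Omega^n$-measure to a constant $f_\infty$. By (a), the $f_j$ are bounded in $L^{2s}(\omega_j^n)$. Also $\int_S\omega_j^n\le C|S|^{1-1/q}$ for every set $S$. It follows that $\int_M|f_j-f_\infty|^2\omega_j^n\to0$, which contradicts the two normalizations.

\medskip\noindent{\bf(3).} By (a) and the claim, $\|f\|^2_{L^{2s}(\omega^n)}\le C\int_M|df|^2_\omega\,\omega^n$ for $f$ of mean zero. By Nash's argument (see \cite{CL}), the heat kernel then satisfies $|H_t-V^{-1}|\le Ct^{-s/(s-1)}$ for all $t>0$. Since $H_t\ge0$,
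\[
G=\int_0^\infty(H_t-V^{-1})\,dt\ge-V^{-1}-C\int_1^\infty t^{-s/(s-1)}dt\ge-C .
\]
As $G(x,\cdot)$ has mean zero, $\int_M|G(x,\cdot)|\,\omega^n\le C$.

For the gradient we follow \cite{GPSS1}. Put $\cG=G(x,\cdot)+C\ge1$, and choose $\beta>0$ with $s(1-\beta)\ge1+\beta$. Green's formula for $\cG^{-\beta}$ gives $\int_M|d\cG|^2_\omega\,\cG^{-1-\beta}\omega^n\le1/\beta$. Applying (a) to truncations of $\cG^{(1-\beta)/2}$ gives $\int_M\cG^{1+\beta}\omega^n\le C$. The Cauchy--Schwarz inequality then bounds $\int_M|d\cG|_\omega\,\omega^n$. \qed

\medskip
Corollary \ref{cycor} follows at once, since the densities $e^{F_j}$ are then uniformly bounded above and below.

\section{Degenerations along hyperbolic foliations}\label{secex}

We prove Theorems \ref{blow} and \ref{sharp} with one model, of real dimension $2m+2$ for $m=1,2$. For $m=1$ the underlying Liouville domain is of the kind found by McDuff, Geiges and Mitsumatsu \cite{Mc,Ge,Mi}. For $m=2$ it is a disc bundle over Inoue's solvmanifold \cite{I}. The singularity is an analogue of Pogorelov's \cite{P}, with his segment replaced by leaves that have no boundary.

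\subsection{The model}
Choose $A\in SL(m+1,\mathbb Z)$ which, in suitable linear coordinates $(x,y)\in\R^m\times\R$, has the form
\[
A(x,y)=(e^{-s_0/m}Ox,\ e^{s_0}y),\qquad s_0>0,\quad O\in SO(m).
\]
For $m=1$ take $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. For $m=2$ take the companion matrix of $X^3-X-1$. Let $\mathcal N$ be the quotient of $T^{m+1}\times\R_s\times\{t\in\R^m:|t|\le1\}$ by
\[
(x,y,s,t)\mapsto\big(A(x,y),\ s+s_0,\ Ot\big),
\]
and let $Z=\{t=0\}\subset\mathcal N$. For a constant $\kappa$, put
\[
\theta_0=e^{-s}dy,\quad e_0=-ds,\qquad\theta_i=e^{s/m}dx_i,\quad e_i=dt_i+\kappa t_i\,ds\quad(1\le i\le m).
\]
The identification fixes $\theta_0$ and $e_0$, and rotates both $(\theta_i)$ and $(e_i)$ by $O$. So we obtain an almost complex structure $J$ on $\mathcal N$ by declaring the forms $e_j+\sqrt{-1}\,\theta_j$, $0\le j\le m$, to be of type $(1,0)$. A form $\sum Q_{jk}\,e_j\wedge\theta_k$ is a positive $(1,1)$-form exactly when the real matrix $Q$ is symmetric and positive definite. Its top power is $\det Q$ times a fixed volume form.

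Let $r=|t|$ if $m=2$, and $r=t$ if $m=1$. Consider
\[
\lambda=\frac{a(r)}r\sum_{i=1}^mt_i\theta_i+c(r)\theta_0 .
\]
We have $d\theta_0=e_0\wedge\theta_0$ and $d\theta_i=-\frac1me_0\wedge\theta_i$. At a point where $t=(r,0)$, or $t=r$ if $m=1$, we have $dt_1=e_1+\kappa re_0$. There the nonzero entries of the matrix of $d\lambda$ are
\[
\begin{pmatrix}Q_{11}&Q_{10}\\Q_{01}&Q_{00}\end{pmatrix}
=\begin{pmatrix}a'&c'\\ \kappa ra'-a/m&c+\kappa rc'\end{pmatrix},
\]
together with $Q_{22}=a/r$ if $m=2$. Thus $d\lambda$ is of type $(1,1)$ if and only if
\begin{equation}\label{type}
c'=\kappa ra'-a/m ,
\end{equation}
and its volume density is
\begin{equation}\label{det}
\det Q=\frac{(a^mc)'}{m\,r^{m-1}} .
\end{equation}
Given (\ref{type}), the form is positive wherever $a'>0$, $\det Q>0$ and, if $m=2$, $a/r>0$. We use the following particular solutions, which are positive away from $Z$:
\begin{align*}
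m=1:&\qquad\kappa=3,\qquad(a_0,c_0)=(t,\,t^2);\\
m=2:&\qquad\kappa=\tfrac{11}2,\qquad(a_0,c_0)=(r^{1/3},\,r^{4/3}).
\end{align*}
Let $\lambda_0$ be the corresponding $1$-form.

\begin{lemma}\label{close}
The manifold $\mathcal N$ embeds in a closed connected manifold $M$ so that $J$ extends to $M$ and $d\lambda_0$ extends to a compatible symplectic form $\omega_0$ on $M\setminus Z$. If $m=1$, we can also arrange that $Z$ separates $M$, and that the part of $M\setminus\mathcal N$ on the side $t>0$ contains a copy of $T^2\times D^2$ on which $\omega_0$ and $J$ are products.
\end{lemma}

\begin{proof}
Write $\lambda_0=\sum p_i\,dx_i+p_0\,dy$ locally. Away from $Z$, the Liouville field is $\sum_{j=0}^mp_j\partial_{p_j}$ in the coordinates $(x,y,p)$. The function $a_0^mc_0$ is homogeneous of degree $m+1$ in $p$, and it increases with $r$. So the Liouville field points outward along $\partial\mathcal N$, which is therefore convex of contact type.

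Every closed cooriented contact manifold is the concave boundary of a compact symplectic manifold, called a cap \cite{EH,CE,La}. In dimension three, the cap can be chosen to contain a symplectic torus of square zero \cite[Theorem 1.13]{EMM}. Attach a separate cap to each component of $\partial\mathcal N$, after rescaling it and inserting a piece of the symplectization. The torus has a product symplectic neighbourhood. Extend $J$ compatibly over the caps, taking a product structure on a smaller such neighbourhood.
\end{proof}

\begin{lemma}\label{glue}
Let $(a,c)$ solve {\rm(\ref{type})} and define a smooth positive form $d\lambda$ on $\mathcal N$. Suppose that $(a,c)$ is sufficiently close to $(a_0,c_0)$ in $C^\infty(\frac14\le|r|\le1)$. Then we can change $(a,c)$ on that region so that $d\lambda$ extends by $\omega_0$ to an almost K\"ahler form $\omega$ on $(M,J)$. All the resulting forms are cohomologous. They tend smoothly to $\omega_0$ outside $\{|r|<\frac14\}$ as $(a,c)\to(a_0,c_0)$.

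If $m=1$, the construction applies separately on the two sides, and on either side $(a_0,c_0)$ and $\omega_0$ may be replaced by a positive multiple.
\end{lemma}

\begin{proof}
We work on $r\ge\frac14$; for $m=1$ the other side is treated in the same way. Let $\zeta$ equal $1$ for $r\le\frac13$ and $0$ for $r\ge\frac12$. Let $\beta\ge0$ be a nonzero bump function supported in $(\frac12,\frac34)$. Put
\[
\tilde a=\zeta a+(1-\zeta)a_0+k\beta ,
\]
and define $\tilde c$ by (\ref{type}) and $\tilde c(\frac14)=c(\frac14)$. For $r\ge\frac34$ the difference $\tilde c-c_0$ is constant. This constant is an affine function of $k$, with slope
\[
\int(\kappa r\beta'-\beta/m)\,dr=-(\kappa+1/m)\int\beta\,dr\ne0 .
\]
So it vanishes for a unique $k$, and $k\to0$ as $(a,c)\to(a_0,c_0)$. Positivity is an open condition. Two forms obtained in this way differ by the differential of a smooth $1$-form supported in the interior of $\mathcal N$.
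\end{proof}

\subsection{Proof of Theorem \ref{blow}}
Take $m=2$. Let $f$ solve
\[
f'(u)=-\frac{5f^4}{4+11uf^3},\qquad f(0)=1 .
\]
The solution is smooth, positive and decreasing on $[0,\infty)$. The function $w=uf^3$ satisfies
\begin{equation}\label{auto}
u\,w'=\frac{4w(1-w)}{4+11w},
\end{equation}
so it increases from $0$ to $1$. Put $a(r)=rf(r^2)$ and $c(r)=f(r^2)^{-2}$. Then $\lambda$ is smooth across $Z$. With $w=w(r^2)$, we compute
\[
\frac{ra'}a=\frac{4+w}{4+11w}>0,\qquad c'=\frac{20a}{4+11w}=\frac{11}2ra'-\frac a2,\qquad a^2c=r^2 .
\]
Thus (\ref{type}) holds, $d\lambda$ is positive, and $\det Q=1$ by (\ref{det}). These properties are shared by
\[
a_\varepsilon(r)=\varepsilon^{1/3}a(r/\varepsilon),\qquad c_\varepsilon(r)=\varepsilon^{4/3}c(r/\varepsilon).
\]
We have $a_\varepsilon(r)^3=r\,w(r^2/\varepsilon^2)$ and $c_\varepsilon=r^2/a_\varepsilon^2$. Equation (\ref{auto}) is autonomous in $\log u$, so $(a_\varepsilon,c_\varepsilon)\to(a_0,c_0)$ smoothly on $\frac14\le r\le1$.

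For small $\varepsilon$, Lemma \ref{glue} gives cohomologous almost K\"ahler forms $\omega_\varepsilon$ on the fixed manifold $(M^6,J)$. Let $\Omega$ be one of them. On $\{r\le\frac14\}$ the volume form $\omega_\varepsilon^3$ does not depend on $\varepsilon$, and it agrees with $\omega_0^3$ off $Z$. Elsewhere it converges smoothly to $\omega_0^3$. So $\omega_\varepsilon^3$ converges smoothly to a positive volume form on $M$. On the other hand, along $Z$,
\[
\omega_\varepsilon=\varepsilon^{-2/3}(e_1\wedge\theta_1+e_2\wedge\theta_2)+\varepsilon^{4/3}\,e_0\wedge\theta_0 ,
\]
which is unbounded. For $n>3$, take the product with a fixed compact K\"ahler manifold. \qed

\subsection{Proof of Theorem \ref{sharp}}
Take $m=1$.

\medskip\noindent{\bf(a).} The pair $(a,c)=(t,\,t^2+\varepsilon)$ solves (\ref{type}), and $\det Q=3t^2+\varepsilon$. Lemma \ref{glue} gives cohomologous forms $\omega_\varepsilon$. Let $\Omega$ be one of them. Then $\gamma\le e^{F_\varepsilon}\le C$ for a continuous function $\gamma$ which is a multiple of $t^2$ near $Z$ and is positive off $Z$.

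Near $Z$ we have $dt=e_1+3te_0$, and hence
\[
|dt|^2_{\omega_\varepsilon}\det Q=Q_{00}-6tQ_{01}+9t^2Q_{11}=4t^2+\varepsilon .
\]
Let $f_\varepsilon=t/\sqrt\varepsilon$ on $\{|t|\le\sqrt\varepsilon\}$, and let $f_\varepsilon=\pm1$ on the two components of the complement. Its Dirichlet energy is $O(\sqrt\varepsilon)$. Its variance is bounded below, because both sides of $Z$ have volume bounded below. So the first eigenvalue $\lambda_1$ of $\omega_\varepsilon$ tends to zero. Green's formula at a maximum point of the modulus of an eigenfunction gives $\sup_x\int_M|G_\varepsilon(x,\cdot)|\,\omega_\varepsilon^2\ge1/\lambda_1$. This proves (a).

\medskip\noindent{\bf(b).} Choose $0<\rho\ll\varepsilon\ll\delta<1$. Let $a$ be a smooth concave function equal to $\min(t,\delta t)$ for $|t|\ge\rho$. Define $c$ by (\ref{type}) and $c(0)=\varepsilon$. On $|t|\le\rho$ we have $\delta\le a'\le1$, $c=\varepsilon+O(\rho^2)$ and $ac'=O(\rho^2)$. So $\det Q>0$ there. For $t\ge\rho$ and $t\le-\rho$ respectively,
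\[
(a,c)=(\delta t,\ \delta t^2+\varepsilon_+),\qquad(a,c)=(t,\ t^2+\varepsilon_-),
\]
where $\varepsilon_\pm=\varepsilon+O(\rho^2)$. Lemma \ref{glue} gives an almost K\"ahler form $\omega^\delta$ which equals $\omega_0$ on one cap and $\delta\omega_0$ on the cap containing $T^2\times D^2$. The forms $\omega^\delta$ are bounded independently of $\delta$.

Let $\pi:T^2\times D^2\to D^2$ be the projection. For each $j$, choose a smooth compactly supported form $\eta_j\ge0$ on $D^2$, of area at most $1$, for which every path from the centre to the boundary has length at least $j$. Suitable truncations of a multiple of the cusp metric $|dz|^2/(|z|\log|z|)^2$ have these properties. Put
\[
\omega_j=\omega^{\delta_j}+\pi^*\eta_j,\qquad\text{where }\delta_j\sup|\eta_j|\le1 .
\]
This is an almost K\"ahler form with $[\omega_j]\cdot[\Omega]\le C$. The first cap shows that $[\omega_j]^2\ge c$. On $T^2\times D^2$ we have
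\[
\omega_j^2=\delta_j^2\omega_0^2+2\delta_j\,\omega_0\wedge\pi^*\eta_j\le C\Omega^2 ,
\]
and elsewhere $\omega_j$ is bounded. Finally $\omega_j\ge\pi^*\eta_j$, so $\diam(M,\omega_j)\ge j$. \qed

\end{document}
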